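# Rigid envelopes, amenable absorption and Cartan rigidity for $L^2$-deformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** De Santiago, Hayes, Hoff and Sinclair proved that a diffuse subalgebra which is rigid for a mixing s-malleable deformation lies in a largest rigid subalgebra, its rigid envelope. We find the optimal constant in their theorem and extend it to the semigroups of all mixing closable derivations. For derivations into the coarse bimodule, we show that the envelope is even the largest *approximately* rigid subalgebra containing the given one. We also show that the normalizer of any diffuse amenable subalgebra generates an approximately rigid algebra. Consequently, if $\beta_1^{(2)}(G)>0$, then $L(G)$ has no Cartan subalgebra, and every free ergodic probability measure preserving action of $G$ gives a factor with a unique Cartan subalgebra. No weak amenability is assumed.

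## 1. Introduction

### 1.1 Setting

Let $(M,\tau)$ be a tracial von Neumann algebra. The algebras in our statements have separable predual, and embeddings preserve the trace. Subalgebras are unital von Neumann subalgebras of $M$, or of a corner $pMp$ when this is specified. We consider two kinds of deformation.

An *s-malleable deformation* consists of a tracial algebra $\widetilde M\supset M$, a continuous trace-preserving flow $(\alpha_t)$ on it, and an involutive trace-preserving automorphism $\beta$ with $\beta|_M=\mathrm{id}$ and $\beta\alpha_t=\alpha_{-t}\beta$. In this case put $|x|_t=\|\alpha_t(x)-x\|_2$.

For the second kind, let $\mathcal H$ be a normal $M$-bimodule with an antiunitary involution satisfying $J(a\xi b)=b^*(J\xi)a^*$. By a *derivation* $\delta$ we mean the closure of a closable derivation into $\mathcal H$, defined on a weakly dense unital $*$-subalgebra, with $J\delta(x)=\delta(x^*)$. Put
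$$\Delta=\delta^*\delta,\qquad \varphi_t=e^{-t\Delta},\qquad |x|_t^2=2\langle x-\varphi_t x,x\rangle .$$
Call $\delta$ *coarse* if $\mathcal H$ embeds in $(L^2M\otimes L^2M)^{\oplus\mathbb N}$. These derivations give Peterson's $L^2$-deformations [Pe]. Call $\delta$ *mixing* if $\sup_{\|b\|\le1}|\langle a_n\xi b,\eta\rangle|\to0$ for all $\xi,\eta\in\mathcal H$ and all bounded weakly null sequences $(a_n)$. Coarse derivations are mixing.

In both settings put $\varepsilon_t(Q)=\sup\{|x|_t:x\in Q,\ \|x\|\le1\}$. The algebra $Q$ is *rigid* if $\varepsilon_t(Q)\to0$ as $t\to0$. It is *approximately rigid* if it is the direct sum of an amenable algebra and a rigid one. For coarse derivations, this agrees with the definition by increasing unions in [dSHHS], by their Proposition 7.7.

### 1.2 Previous results

The main theorem of [dSHHS] (Theorems 1.2 and 1.3) concerns s-malleable deformations. It says that a rigid $A$ with $A'\cap\widetilde M\subset M$ lies in a largest rigid subalgebra $P$, and that $\varepsilon_{2t}(P)\le24\,\varepsilon_t(A)$. The authors transfer this to coarse derivations using Dabrowski's dilation [Da]. They also show that rigidity passes to several weak normalizers, extending [Pe].

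Their Conjecture 1 asks for an extension to approximately rigid algebras: two such algebras with diffuse intersection should generate another one. Its consequence for free group factors, the Peterson–Thom conjecture, has since been proved with random matrices [Hay, BeC, BoC]. For general derivations, two parts of the problem have been understood only in special cases.

*Absorption.* Theorems saying that a subalgebra contains every amenable algebra meeting it diffusely are known for free and amalgamated free products [Po83, Ho, BH], for free Gibbs laws [HJNS], and in the setting of hyperbolic groups [ACFI].

*Normalizers of amenable subalgebras.* Ozawa–Popa [OP1, OP2] and Popa–Vaes [PV] control these under completely bounded approximation properties. In particular, [PV] proves uniqueness of Cartan subalgebras for actions of *weakly amenable* groups with $\beta_1^{(2)}>0$. Ioana [Io] treats amalgamated free products. Dabrowski and Ioana [DI] prove absence of Cartan subalgebras for algebraic derivations and for Lipschitz conjugate variables. They conjecture it for every unbounded coarse derivation whose domain contains a non-amenability set.

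### 1.3 New results

**Theorem A (optimal envelope theorem).** *Let $A\subset M$ be rigid, and assume one of the following.*

1. *The deformation is s-malleable and $A'\cap\widetilde M\subset M$.*
2. *The deformation comes from a mixing derivation and $A$ is diffuse.*

*Then there is a largest rigid subalgebra $P\supset A$, and $\varepsilon_{2t}(P)\le C\varepsilon_t(A)$ for all $t>0$. Here $C=2\sqrt2$ in case 1 and $C=2$ in case 2. Both constants are optimal.*

In case 1, only the constant is new. The next two theorems go beyond rigid subalgebras.

**Theorem B (absorption).** *Let $\delta$ be coarse.*

1. *If $Q\subset pMp$ is amenable and $A\subset Q$ is any diffuse subalgebra, then $\varepsilon_{2t}(Q)\le20\,\varepsilon_t(A)$.*
2. *The envelope $P$ of a diffuse rigid subalgebra contains every approximately rigid $Q\subset M$ for which $Q\cap P$ is diffuse.*

For example, if $M\cap\ker\delta$ is diffuse, it contains every amenable subalgebra meeting it diffusely.

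Theorem B is false under hypothesis 1 of Theorem A alone. For Popa's deformation of a Bernoulli crossed product $M=L^\infty(X)\rtimes\mathbb Z$, the algebra $L(\mathbb Z)$ satisfies that hypothesis, while $M$ is amenable and not rigid.

**Theorem C (normalizers).** *Let $\delta$ be coarse, let $B$ be tracial, and deform $B\bar\otimes M$ by $\mathrm{id}\otimes\varphi_t$. Let $A\subset B\bar\otimes M$ be amenable with $A\not\prec B$, and let $P$ be generated by its normalizer. Then there is a central projection $z\in P$ such that $Pz$ is amenable relative to $B$ and $P(1-z)$ is rigid.*

*In particular, $\mathcal N_M(A)''$ is approximately rigid for every diffuse amenable $A\subset M$.*

Intertwining and relative amenability are recalled in Sections 4 and 5.

**Corollary D.** *Let $\delta$ be coarse, and let $Q_1,Q_2$ be approximately rigid with diffuse intersection. Then $Q_1\vee Q_2$ is approximately rigid in each of the following cases.*

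1. *$Q_1\cap Q_2$ contains a diffuse rigid subalgebra. This is automatic if $Q_1$ or $Q_2$ has no amenable summand.*
2. *$Q_1\cap Q_2$ contains a diffuse amenable subalgebra that is regular in both $Q_1$ and $Q_2$.*

**Corollary E.**

1. *A nonamenable $\mathrm{II}_1$ factor with a diffuse regular amenable subalgebra is $L^2$-rigid in the sense of [Pe]. Hence the conjecture of Dabrowski and Ioana holds.*
2. *Let $G$ be any countable group with $\beta_1^{(2)}(G)>0$. Then $L(G)$ has no Cartan subalgebra. For every free ergodic probability measure preserving action, $L^\infty(X)$ is the only Cartan subalgebra of $L^\infty(X)\rtimes G$ up to unitary conjugacy.*
3. *If $n\ge2$ and $X_1,\dots,X_n$ have finite free Fisher information, then $W^*(X_1,\dots,X_n)$ has no Cartan subalgebra.*

We do not prove Conjecture 1 of [dSHHS] in full. In particular, two amenable algebras in general position are not covered. We also use Peterson's original $L^2$-deformations throughout. We make no claim for the variant in [PS] and [dSHHS, Definition 7.2], where the bimodule is required to be coarse only over a subalgebra.

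### 1.4 Method and credit

The main new step is Theorem 4.2. It says that an amenable subalgebra can move only as fast as the functional $x\otimes y^{\mathrm{op}}\mapsto\tau(x\varphi_t(y))$ acquires a normal part. That normal part then replaces weak amenability.

The dilations in Section 2 are versions of those of Dabrowski [Da] and of Junge, Ricard and Shlyakhtenko. We prove the properties we need. Section 3 refines the argument of Popa and Vaes presented in [dSHHS]. The use of creation operators against an amenable subalgebra in Section 4 is inspired by [BCa, Oz]. The spectral gap argument in Section 5 follows [OP1, OP2, PV].

## 2. Two dilations

We use the following standard facts; see [DL] and [Pe, §2]. The maps $\varphi_t$ are normal, unital, completely positive and trace-preserving. The space $\mathcal D=M\cap\operatorname{dom}\delta$ is a $*$-algebra and a core, and $\delta$ obeys the Leibniz rule on it. The spectral theorem gives
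$$2\int_0^t\|\delta\varphi_sx\|^2ds=\|x\|_2^2-\|\varphi_tx\|_2^2=\tfrac12|x|_{2t}^2.\tag{2.1}$$

A *dilation* of a map $\chi:M\to M$ is an embedding $\theta:M\to N$ into a tracial algebra $N\supset M$ with $E_M\theta=\chi$. Write $\theta^*:N\to M$ for its trace adjoint, which is unital and completely positive. If $\theta$ dilates $\varphi_t$, then $\|\theta(x)-x\|_2=|x|_t$.

A dilation can be iterated. Put $N_0=M$ and $\theta_0=\mathrm{id}$. Let $N_{j+1}=N_j*_MN$, where $M$ is embedded in $N_j$ by $\theta_j$. Let $\iota_j:N\to N_{j+1}$ be the inclusion, and put $\theta_{j+1}=\iota_j\theta$. Then
$$\theta_n=\chi^n+\sum_{j<n}\iota_j(\theta-\chi)\chi^{n-1-j}.\tag{2.2}$$
For $\xi,\eta\in L^2N\ominus L^2M$ we have $\iota_j\xi\perp N_j$. Freeness with amalgamation gives
$$\langle a(\iota_j\xi)b,\iota_j\eta\rangle=\langle\theta_j^*(a)\,\xi\,\theta_j^*(b),\eta\rangle\qquad(a,b\in N_j).\tag{2.3}$$
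By (2.2), $\theta_n$ dilates $\chi^n$, and $\theta_j^*=(\chi^*)^j$ on $N_0=M$.

**Lemma 2.1.** *For every derivation and every $t>0$, the map $\varphi_t$ has a dilation $\alpha:M\to\widetilde M$ such that $m=\alpha-\varphi_t$ satisfies, for all $a,b,x,y\in M$,*
$$\langle a\,m(x)\,b,m(y)\rangle=2\int_0^t\langle\varphi_s(a)(\delta\varphi_{t-s}x)\varphi_s(b),\delta\varphi_{t-s}y\rangle\,ds.\tag{2.4}$$

*Proof.* For $r>0$ put $\Delta_r=(1-\varphi_r)/r$ and $\varphi^r_s=e^{-s\Delta_r}$. By [Sh], some tracial $N\supset M$ contains a self-adjoint $X$ with $E_M(X)=0$ and $E_M(XxX)=\varphi_r(x)/2r$. The derivation $d_r=i[X,\cdot\,]$ satisfies $\langle d_rx,d_ry\rangle=\langle\Delta_rx,y\rangle$.

Take $k=t/n$ and $\theta=\operatorname{Ad}e^{i\sqrt{2k}X}$. As maps on $M$, in operator norm,
$$\chi=1-k\Delta_r+O(k^{3/2}),\qquad \theta-\chi=\sqrt{2k}\,d_r+O(k),$$
and $\chi^*$ has the same expansion as $\chi$. Insert these in (2.2) and (2.3), and take an ultraproduct over $n$. The Riemann sums converge, so we obtain a dilation of $\varphi_t^r$ satisfying (2.4) with $d_r,\varphi^r$ in place of $\delta,\varphi$.

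Now take an ultraproduct as $r\to0$. It remains to show that the right-hand sides converge. By (2.1), we may assume $x,y\in\mathcal D$. The integrands are then uniformly bounded, so it suffices to treat a fixed $s\in(0,t)$.

Write $\mathcal E(x,y)=\langle\delta x,\delta y\rangle$. The Leibniz rule and the involution $J$ give, on $\mathcal D$,
$$2\langle(\delta x)b,\delta y\rangle=\mathcal E(xb,y)+\mathcal E(x,yb^*)-\mathcal E(b,x^*y).\tag{2.5}$$
The same identity holds for $d_r$ and its form $\mathcal E_r$. We have $\mathcal E_r\le\mathcal E$ and $\mathcal E_r\to\mathcal E$. Since $a\,\delta x=\delta(ax)-(\delta a)x$, it follows that
$$\langle a(d_rx)b,d_ry\rangle\to\langle a(\delta x)b,\delta y\rangle\qquad(a,b,x,y\in\mathcal D).$$

So we only need to replace $\varphi^r$ by $\varphi$ in the integrand. By the spectral theorem, a difference $w=(\varphi_s^r-\varphi_s)b$ satisfies $\|w\|_2\to0$ and $\|d_rw\|\to0$, and likewise at time $t-s$. This deals with $x$ and $y$. For $x'=\varphi_{t-s}x$, formula (2.5) gives
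$$2\|(d_rx')w\|^2\le2\|x'ww^*\|_2\|\Delta x'\|_2+\|d_r(ww^*)\|\,\|\delta(x'^*x')\|\to0.$$
This deals with $b$, and taking adjoints deals with $a$. ∎

For this dilation, let $\mathcal K\subset L^2\widetilde M\ominus L^2M$ be the closed span of $M\,m(M)\,M$. Formula (2.4) has two consequences.

**(K1)** *If $\delta$ is mixing and $A$ is diffuse, then $\mathcal K$ has no nonzero $A$-central vector.* Indeed, for weakly null unitaries $u_n\in A$, dominated convergence gives $\langle u_n\xi u_n^*,\eta\rangle\to0$ for $\xi,\eta\in\mathcal K$.

**(K2)** *If $\delta$ is coarse, then $\mathcal K$ embeds in $(L^2M\otimes L^2M)^{\oplus\mathbb N}$.* Indeed, (2.4) defines a normal functional of $a\otimes b^{\mathrm{op}}\in M\bar\otimes M^{\mathrm{op}}$.

When $\delta$ is coarse, we may assume that $\mathcal H=(L^2M\otimes L^2M)^{\oplus\mathbb N}$ with the standard involution $J_0(a\otimes b)=b^*\otimes a^*$. To see this, take an embedding $U$, put $\bar U=J_0UJ$, and replace $U$ by $\frac12(U+\bar U)\oplus\frac1{2i}(U-\bar U)$. Let $\Omega_i$ be the vector $1\otimes1$ in the $i$-th summand.

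**Lemma 2.2.** *Let $\delta$ be coarse and $h>0$. There are a dilation $\alpha:M\to\widetilde M$ of $\varphi_h$ and a standard free semicircular family $(S_i)\subset\widetilde M$, free from $M$, such that for all $a,b,x\in M$,*
$$\langle\alpha(x),aS_ib\rangle=\sqrt{2/h}\int_0^h\langle\delta\varphi_{h-s}x,\varphi_s(a)\Omega_i\varphi_s(b)\rangle\,ds.\tag{2.6}$$

*Proof.* Put $k=h/n$. All limits are as $n\to\infty$, and we suppress $n$ from the notation. Let $\theta:M\to N$ be the dilation of $\varphi_k$ from Lemma 2.1, with bimodule $\mathcal K$. Put $D=(\theta-\varphi_k)/\sqrt{2k}$, so that $\|Dx\|_2\le\|\delta x\|$. Let $\mathcal H_0$ be the closed sub-bimodule generated by the range of $\delta$.

*Step 1: increments with exact covariance.* Let $x,y\in\operatorname{dom}\delta$. By (2.4), the functionals $\langle a(Dx)b,Dy\rangle$ converge to $\langle a(\delta x)b,\delta y\rangle$ in the *norm* of $(M\bar\otimes M^{\mathrm{op}})_*$. Here we use that $\delta\varphi_sx\to\delta x$ and that $\varphi_s\otimes\varphi_s\to\mathrm{id}$ pointwise on $L^1$ as $s\to0$.

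For a finite tuple $(x_l)$, these functionals have positive matrix densities $g_n\to g$ in $L^1$. The Powers–Størmer inequality gives $g_n^{1/2}\to g^{1/2}$ in $L^2$. There are bimodule partial isometries $U_n$ and $U$ identifying the rows of these square roots with $(Dx_l)$ and $(\delta x_l)$ respectively. Then $V=U_nU^*$ satisfies $\|V\delta x_l-Dx_l\|_2\to0$.

A diagonal argument gives bimodule contractions $V:\mathcal H\to\mathcal K$, vanishing on $\mathcal H_0^\perp$, with
$$\|V\delta x-Dx\|_2\to0\qquad(x\in\operatorname{dom}\delta).\tag{2.7}$$
After averaging $V$ with $\xi\mapsto(VJ\xi)^*$, we may assume $VJ\xi=(V\xi)^*$. Since $\|V\xi\|\to\|\xi\|$ on $\mathcal H_0$, the operators $V^*V$ converge strongly to the projection onto $\mathcal H_0$.

Enlarge $N$ by freely adjoining a standard semicircular family $(X_i)$, and embed $\mathcal H$ in $L^2N$ by $a\Omega_ib\mapsto aX_ib$. This copy of $\mathcal H$ is orthogonal to $L^2M\oplus\mathcal K$. Thus
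$$\widehat V=V\oplus(1-V^*V)^{1/2}:\mathcal H\to L^2N\ominus L^2M$$
is a bimodule isometry, and it still satisfies (2.7). The vectors $s_i=\widehat V\Omega_i$ are self-adjoint, and
$$\langle as_ib,s_{i'}\rangle=\mathbf 1_{i=i'}\,\tau(a)\tau(b)\qquad(a,b\in M).\tag{2.8}$$

*Step 2: the increments are small.* Let $x=x^*\in\mathcal D$ and $w=\theta(x)-x$. Then
$$w^2=(\theta(x^2)-x^2)-xw-wx.$$
For $y\in\mathcal D$ we have $\|\varphi_ky-y\|_2=o(\sqrt k)$. So (2.7) and the Leibniz rule give $\|w^2\|_2=o(\sqrt k)$. Since $Dx=(w-E_Mw)/\sqrt{2k}$, we get $\|Dx\|_4^4=o(n)$.

The vector $V\Omega_i$ is asymptotically approximated in $L^2$ by fixed finite sums of terms $a(Dx)b$. The other component of $s_i$ converges in $\mathcal H$, so it is approximated by fixed finite sums of terms $aX_lb$. Diagonalizing, we obtain self-adjoint $s_i'\in N\ominus M$ with $\|s_i-s_i'\|_2\to0$ and $\|s_i'\|_4^4=o(n)$. By Hölder's inequality, $\|s_i'\|_3^3=o(\sqrt n)$.

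*Step 3: a central limit theorem.* Iterate $\theta$ $n$ times and put $Z_i=n^{-1/2}\sum_{j<n}\iota_j(s_i')$. Let $F(Z)$ be the trace of a fixed finite product of elements of $M$ and exponentials $\exp(\sqrt{-1}\,\lambda Z_i)$ with $\lambda\in\mathbb R$.

We use Lindeberg's replacement method. Adjoin a standard free semicircular family $(Y_{ij})$, free from $N_n$. For $j=n-1,\dots,0$ in turn, replace the tuple $(\iota_js_i')_i$ by $(Y_{ij})_i$. At step $j$, expand $F$ by Duhamel's formula in the $j$-th increment $(d_i)$, which is either $(n^{-1/2}\iota_js_i')$ or $(n^{-1/2}Y_{ij})$.

The terms of order one and two are integrals of expressions $\tau(ad_i)$ and $\tau(ad_ibd_{i'})$. Here $a,b$ are uniformly bounded elements of $N_j*W^*(Y_{il}:l>j)$, an algebra that is free from $N_{j+1}$ over $N_j$. For either choice of increment, the first-order terms vanish. By (2.3), (2.8) and freeness, either choice also gives
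$$\tau(ad_ibd_{i'})=n^{-1}\mathbf 1_{i=i'}\tau(a)\tau(b)+o(1/n),$$
uniformly in $j,a,b$. The remainder is $O(\max_i\|d_i\|_3^3)=o(1/n)$, where $i$ runs over the finitely many indices in $F$.

Summing over $j$, we see that $F(Z)$ converges to its value at a standard semicircular family free from $M$. By approximation, the same holds with bounded continuous functions in place of exponentials.

Let $f$ be truncation to $[-3,3]$. Since $\|Z_i\|_2\to1$, we have $\|Z_i-f(Z_i)\|_2\to0$. In the ultraproduct of the $N_n$, put $S_i=(f(Z_i))_n$ and $\alpha=(\theta_n)_n$. Then $\alpha$ dilates $\varphi_h$, and $(S_i)$ has the required distribution.

*Step 4: the formula.* By (2.2) and (2.3), $\langle\theta_n(x),aZ_ib\rangle$ differs by $o(1)$ from
$$\sqrt{2/h}\;k\sum_{j<n}\big\langle D\varphi_{h-(j+1)k}x,\ \widehat V\big(\varphi_{jk}(a)\Omega_i\varphi_{jk}(b)\big)\big\rangle .$$
For $x\in\mathcal D$, the set $\{\varphi_sx:0\le s\le h\}$ is compact in the graph norm, so (2.7) holds uniformly on it. This proves (2.6) for $x\in\mathcal D$. Both sides are $L^2$-continuous in $x$, which finishes the proof. ∎

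## 3. Proof of Theorem A

Let $\alpha:M\to\widetilde M\supset M$ be an embedding. For a subalgebra $N\subset M$, let $c_N$ be the element of least $2$-norm in the closed convex hull of $\{\alpha(w)w^*:w\in\mathcal U(N)\}$. It is a contraction, and $\alpha(x)c_N=c_Nx$ for $x\in N$.

**Lemma 3.1.** *Let $v\in\widetilde M$ be a unitary with $\alpha(a)v=va$ for $a\in A$, and suppose $v^*c_A\in M$. Then*
$$\|v-E_Mv\|_2\le\tfrac1{\sqrt2}\sup_{u\in\mathcal U(A)}\|\alpha(u)-u\|_2 .$$

*Proof.* Since $v^*\alpha(u)u^*=uv^*u^*$, we have $v^*c_A=E_{A'\cap\widetilde M}(v^*)$. This element lies in $M$, so $\|v-E_Mv\|_2^2\le1-\|c_A\|_2^2$.

The element $c_A$ is the orthogonal projection of $1$ onto the vectors fixed by all the maps $\xi\mapsto\alpha(u)\xi u^*$. Hence $\|c_A\|_2^2=\tau(c_A)$. Finally, $1-\operatorname{Re}\tau(\alpha(u)u^*)=\frac12\|\alpha(u)-u\|_2^2$. ∎

In each case of Theorem A, we construct for every $t>0$ a subalgebra $P_t$ that contains all rigid $N\supset A$ and satisfies $\varepsilon_{2t}(P_t)\le C\varepsilon_t(A)$. Then $P=\bigcap_tP_t$ is the required algebra.

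**Case 1.** We use Popa's lemma [dSHHS, Proposition 3.3]: if $N$ is rigid and $N'\cap\widetilde M\subset M$, there is a unitary $v_N\in\widetilde M$ with $\alpha_t(x)v_N=v_Nx$ for $x\in N$. Put $v=v_A$ and
$$P_t=\{x\in M:v^*\alpha_t(x)v\in M\}.$$
If $N\supset A$ is rigid, then $v^*v_N\in A'\cap\widetilde M\subset M$, so $N\subset P_t$.

For a contraction $x\in P_t$, write $\alpha_t(x)=vx'v^*$ with $x'\in M$. Applying $\beta$ gives $\alpha_{-t}(x)=\beta(v)x'\beta(v)^*$. By Lemma 3.1,
$$|x|_{2t}\le2\|v-\beta(v)\|_2\le4\|v-E_Mv\|_2\le2\sqrt2\,\varepsilon_t(A).$$

**Case 2.** Take $\alpha$ from Lemma 2.1. For subalgebras $N_1,N_2\supset A$, the element $c_{N_1}^*c_{N_2}$ commutes with $A$. It lies in the closed span of $M\alpha(M)M$, which is $L^2M\oplus\mathcal K$. By (K1),
$$c_{N_1}^*c_{N_2}\in M.\tag{3.1}$$

Let $N\supset A$ be rigid, and let $q$ be the kernel projection of $c_N$. By (3.1), $q\in M$. Suppose $q\ne0$. For $w\in\mathcal U(N)$ we have $|qw|_s\le|q|_s+\varepsilon_s(N)$. So there is $s\in(0,t)$ with $\langle\varphi_s(qw),qw\rangle\ge\tau(q)/2$ for all such $w$. Jensen's inequality for the spectral measure of $qw$ gives
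$$\tau(\alpha(q)\alpha(w)w^*q)=\langle\varphi_t(qw),qw\rangle\ge2^{-t/s}\tau(q).$$
Averaging over $w$ contradicts $c_Nq=0$.

Thus $c_N=v_N|c_N|$, where $|c_N|\in M$ is injective and $v_N$ is a unitary implementing $\alpha$ on $N$. Put $v=v_A$. By (3.1),
$$|c_A|\,\big(v^*v_N-E_M(v^*v_N)\big)\,|c_N|=0,$$
so $v^*v_N\in M$. Hence $N\subset P_t:=\{x\in M:v^*\alpha(x)v\in M\}$.

For a contraction $x\in P_t$, compare $\alpha(x)=vx'v^*$ with $E_M(v)x'E_M(v)^*\in M$. By (2.1) and Lemma 3.1,
$$|x|_{2t}=\sqrt2\,\|\alpha(x)-E_M\alpha(x)\|_2\le2\sqrt2\,\|v-E_Mv\|_2\le2\varepsilon_t(A).$$

**Optimality.** A cocycle $c:G\to\ell^2_{\mathbb R}(G)$ defines a coarse derivation on $L(G)$:
$$\delta(u_g)=i\sum_{l\in G}c(g)_l\,u_l\otimes u_{l^{-1}g},\qquad\varphi_t(u_g)=e^{-t\|c(g)\|^2}u_g.\tag{3.2}$$
Take $G=\mathbb Z\times\{1,\sigma\}$ with $\sigma^2=1$. Let $\xi=(\mathbf 1_{\{1\}}-\mathbf 1_{\{\sigma\}})/\sqrt2$ and $c(g)=\lambda_g\xi-\xi$. Then $\|c(g)\|^2=2$ for nontrivial $g\in\mathbb Z$, and $\|c(\sigma)\|^2=4$.

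Since $c$ is bounded, the envelope of $A=L(\mathbb Z)$ is $P=L(G)$. Moreover,
$$\varepsilon_t(A)^2=2(1-e^{-2t}),\qquad\varepsilon_{2t}(P)^2\ge2(1-e^{-8t}).$$
Letting $t\to0$ shows that $C=2$ is optimal in case 2.

The Gaussian s-malleable deformation of $c$ [dSHHS, §4] is mixing, so $A'\cap\widetilde M\subset M$. It satisfies $E_M\alpha_t=\varphi_{t^2}$. The two quantities above become $2(1-e^{-2t^2})$ and $2(1-e^{-16t^2})$, so $C=2\sqrt2$ is optimal in case 1. ∎

**Remark 3.2.** In case 2, $P$ contains every rigid $Q$ with $Q\cap P$ diffuse. Indeed, the envelope of $Q\cap P$ contains both $Q$ and $P$, and so it equals $P$.

## 4. The main inequality

From now on $\delta$ is coarse. Fix a tracial algebra $B$ and put $\mathcal M=B\bar\otimes M$. We keep the symbols $\varphi_t,\delta,\alpha$ for their tensor products with the identity of $B$.

Let $(\mathcal H_t,\xi_t)$ be the pointed $\mathcal M$-bimodule of $\varphi_t$. Thus
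$$\langle x\xi_ty,\xi_t\rangle=\tau(x\varphi_t(y)),\qquad\|x\xi_t-\xi_tx\|=|x|_t.$$
In particular, $|xy|_t\le|x|_t+|y|_t$ for contractions.

The basic construction is $\langle\mathcal M,e_B\rangle=B\bar\otimes\mathbb B(L^2M)$. For $A\subset p\mathcal Mp$, Popa's relation $A\prec B$ means that $p\langle\mathcal M,e_B\rangle p$ carries a nonzero normal $A$-central positive functional. It fails exactly when there are unitaries $a_n\in A$ with $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in\mathcal M$ [Po06b, §2]. For $B=\mathbb C$, it fails exactly when $A$ is diffuse.

### 4.1 The split part of a bimodule

Let $Q\subset p\mathcal Mp$ be amenable, and put
$$\mathcal A=B\otimes_{\min}Q^{\mathrm{op}},\qquad\mathcal C=M\otimes_{\min}\mathcal A .$$
Since $Q$ is semidiscrete [Co, EL], every normal $\mathcal M$-$Q$ bimodule $\mathcal L$ is a representation of $\mathcal C$.

Let $e\in\mathcal C^{**}$ be the central projection with $e\,\mathcal C^{**}=M\bar\otimes\mathcal A^{**}$. Call a functional on $\mathcal C$ *split* if it is supported on $e$, that is, if it extends normally to $M\bar\otimes\mathcal A^{**}$. Composition with $\varphi_h\otimes\mathrm{id}_{\mathcal A}$ preserves split functionals.

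The subspace $e\mathcal L$ is a sub-bimodule. Let $\mathcal R$ be the von Neumann algebra on it generated by the left action of $B$ and the right action $\rho$ of $Q$. Then $M\bar\otimes\mathcal R$ acts normally on $e\mathcal L$.

**Lemma 4.1.** *If $A\subset Q$ and $A\not\prec B$, then $e\mathcal L$ has no nonzero $A$-central vector.*

*Proof.* The functional that such a vector defines on $M\bar\otimes\mathcal R$ is represented by a vector $\eta$ in the standard form $L^2M\otimes L^2\mathcal R$. This vector satisfies $a\eta=\rho(a)\eta$ for $a\in A$. The algebra $B\bar\otimes\mathbb B(L^2M)$ acts normally on this space and commutes with $\rho(A)$. So $\eta$ defines a normal $A$-central functional on it, supported on $p$. Hence $\eta=0$. ∎

Let $\mu_t$ be the positive functional on $\mathcal C$ given by the vector $\xi_tp\in\mathcal H_tp$:
$$\mu_t(x\otimes y^{\mathrm{op}})=\tau(x\varphi_t(y))\qquad(x\in B\otimes_{\min}M,\ y\in Q).$$
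Then $\mu_{t+h}=\mu_t\circ\varphi_h$, where $\varphi_h$ acts on the factor $M$. Define
$$\kappa_t(Q)=\mu_t(e)^{1/2}=\|e(\xi_tp)\|.$$

**Theorem 4.2.** *For every amenable $Q\subset p\mathcal Mp$ and every $t>0$, we have $\varepsilon_{2t}(Q)\le20\,\kappa_t(Q)$.*

### 4.2 Proof of Theorem 4.2

Fix $y\in Q$ with $0\le y\le p$. Suppose $0\le\sigma\le\mu_s$ for some $s\ge0$. The functional $x\mapsto\sigma(x\otimes y^{\mathrm{op}})$ is positive and dominated by $\tau$. We write it as $\tau(x\,\sigma[y])$, where $\sigma[y]\in\mathcal M$ and $0\le\sigma[y]\le1$. Note that $\mu_s[y]=\varphi_sy$ and $(\sigma\circ\varphi_h)[y]=\varphi_h(\sigma[y])$.

Call $\eta\in L^2B\otimes\mathcal H$ *elementary* if it is a finite sum of vectors $b\otimes a\Omega_ia'$ with $b\in B$ and $a,a'\in M$. Define contractions $T_s$ by
$$T_s(b\otimes a\Omega_ia')=b\otimes\varphi_s(a)\Omega_i\varphi_s(a').$$
They converge strongly to the identity as $s\to0$.

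**Step 1: one short time interval.** Let $\sigma$ be as above, let $h>0$, and put $\gamma^2=(\sigma\circ\varphi_h)(e)$. We claim that for elementary $\eta$,
$$\Big|\int_0^h\langle\delta\varphi_s(\sigma[y]),T_{h-s}\eta\rangle\,ds\Big|\le\sqrt{h/2}\,\big(2\gamma\|\eta\|+C_\eta\gamma^2\big),\tag{4.1}$$
where $C_\eta$ depends only on $\eta$.

Take $\alpha$ and $(S_i)$ from Lemma 2.2. Let $w$ be obtained from $\eta$ by replacing each $\Omega_i$ with $S_i$. Then $\|w\|_2=\|\eta\|$ and $\|w\|\le C_\eta$. By (2.6), the integral in (4.1) equals $\sqrt{h/2}\,\langle\alpha(\sigma[y]),w\rangle$.

Consider the positive functional $\tilde\sigma=\sigma\circ(\alpha^*\otimes\mathrm{id})$ on $\widetilde M\otimes_{\min}\mathcal A$, with GNS representation $\pi$ and cyclic vector $\xi$. Its restriction to $\mathcal C$ is $\sigma\circ\varphi_h$. Extend $\pi|_{\mathcal C}$ normally to $\mathcal C^{**}$ and put $\xi'=\pi(e)\xi$, so that $\|\xi'\|=\gamma$. For $W=w^*\otimes y^{\mathrm{op}}$ we have
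$$\langle\pi(W)\xi,\xi\rangle=\langle\alpha(\sigma[y]),w\rangle,\qquad\|\pi(W)\xi\|\le\|\eta\|,\qquad\|\pi(W)^*\xi\|\le\|\eta\|.$$
The two bounds hold because $\tilde\sigma\le\tau$ on $B\otimes_{\min}\widetilde M$. So (4.1) follows, by expanding the inner product, from the identity
$$\langle\pi(W)(\xi-\xi'),\xi-\xi'\rangle=0.\tag{4.2}$$

To prove (4.2), let $E=\tau\otimes\mathrm{id}:\mathcal C\to\mathcal A$. Choose positive contractions $z_\lambda\in\mathcal C$ converging weak$^*$ to $1-e$. Every functional $\tau\otimes\psi$ with $\psi\in\mathcal A^*$ is split, so $E(z_\lambda)\to0$ weakly. After passing to convex combinations, we may assume $\|E(z_\lambda)\|\to0$.

Since $(S_i)$ is free from $M$, we can compute norms in $C^*(M,(S_i))\otimes_{\min}\mathcal A$ in the Fock model [Sh]. There $S_i=\ell_i+\ell_i^*$, with $\ell_i^*x\ell_i=\tau(x)$ for $x\in M$. For $a\in M$,
$$\|z_\lambda(a\ell_i\otimes1)\|^2=\|E(a^*z_\lambda^2a)\|\le\|a\|^2\|E(z_\lambda)\|.$$
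The element $W$ is a finite sum of terms $aS_ia'\otimes c$ with $c\in\mathcal A$. Use the last estimate on the left for $\ell_i$, and its adjoint on the right for $\ell_i^*$. This gives
$$\|z_\lambda Wz_{\lambda'}\|\le\mathrm{const}\cdot\big(\|E(z_\lambda)\|^{1/2}+\|E(z_{\lambda'})\|^{1/2}\big).$$
Apply $\tilde\sigma$ and take the limits in $\lambda$ and then in $\lambda'$. This proves (4.2).

**Step 2: the split part has small energy.** Put $\kappa=\kappa_t(Q)$ and $h=t/n$. Write $\mu_{jh}=\nu_j+\sigma_j$, where $\nu_j=e\mu_{jh}$ is the split part. Since $\nu_j\circ\varphi_h$ is split,
$$\nu_{j+1}=\nu_j\circ\varphi_h+e(\sigma_j\circ\varphi_h).$$
Hence the numbers $\gamma_j^2=(\sigma_j\circ\varphi_h)(e)$ satisfy
$$\sum_{j<n}\gamma_j^2\le\nu_n(1)=\kappa^2.\tag{4.3}$$

The elements $f_j=\nu_j[y]$ satisfy $0\le\varphi_hf_j\le f_{j+1}\le1$. Therefore
$$\|f_{j+1}\|_2^2-\|\varphi_hf_j\|_2^2=\tau\big((f_{j+1}-\varphi_hf_j)(f_{j+1}+\varphi_hf_j)\big)\le2\big(\tau(f_{j+1})-\tau(f_j)\big).$$
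Summing and using (2.1), we get
$$2\sum_{j<n}\int_0^h\|\delta\varphi_sf_j\|^2ds\le\|f_0\|_2^2+2\big(\tau(f_n)-\tau(f_0)\big)\le2\kappa^2.\tag{4.4}$$

**Step 3: summation.** Let $\eta:[0,t]\to L^2B\otimes\mathcal H$ be a step function with elementary values, constant on each of $n_0$ equal subintervals. Take $n$ to be a multiple of $n_0$, and let $\eta_j$ be the value of $\eta$ on $(jh,(j+1)h)$.

We have $\varphi_{jh}y=f_j+\sigma_j[y]$. Apply (4.4) to the first summand, and (4.1) and (4.3) to the second. The Cauchy–Schwarz inequality gives
$$\Big|\sum_{j<n}\int_0^h\langle\delta\varphi_{jh+s}y,T_{h-s}\eta_j\rangle\,ds\Big|\le(1+\sqrt2)\,\kappa\,\|\eta\|_{L^2}+\sqrt{h/2}\;\kappa^2\max_jC_{\eta_j}.$$
The function $\eta$ takes only finitely many values. Letting $n\to\infty$ therefore gives
$$\Big|\int_0^t\langle\delta\varphi_sy,\eta(s)\rangle\,ds\Big|\le(1+\sqrt2)\,\kappa\,\|\eta\|_{L^2}.$$
Such step functions are dense, so (2.1) yields $|y|_{2t}\le2(1+\sqrt2)\kappa\le5\kappa$. Every contraction in $Q$ is a combination of four positive contractions with coefficients of modulus one. Hence $\varepsilon_{2t}(Q)\le20\kappa$. ∎

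### 4.3 Absorption

We use the usual convexity principle: if a group of unitaries moves a vector by at most $\epsilon$, there is an invariant vector within distance $\epsilon$ of it.

**Corollary 4.3.** *If $Q\subset p\mathcal Mp$ is amenable, $A\subset Q$ and $A\not\prec B$, then $\varepsilon_{2t}(Q)\le20\,\varepsilon_t(A)$.*

*Proof.* Put $\zeta=e(\xi_tp)$. For $u\in\mathcal U(A)$ we have $\|u\zeta u^*-\zeta\|\le|u|_t$. The element of least norm in the closed convex hull of the vectors $u\zeta u^*$ is $A$-central. It is zero by Lemma 4.1. Hence $\kappa_t(Q)=\|\zeta\|\le\varepsilon_t(A)$, and Theorem 4.2 applies. ∎

**Proof of Theorem B.** Part 1 is the case $B=\mathbb C$ of Corollary 4.3.

For part 2, write $Q=Qz\oplus Q(1-z)$ with $Qz$ amenable and $Q(1-z)$ rigid. The subalgebra $(Q\cap P)z\subset Qz$ is diffuse. It is rigid because $|xz|_t\le|x|_t+|z|_t$ for contractions $x$. By part 1, $Qz$ is rigid, and so $Q$ is rigid. Remark 3.2 gives $Q\subset P$. ∎

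## 5. Proof of Theorem C

Recall from [OP1] that $N\subset q\mathcal Mq$ is *amenable relative to $B$* if $q\langle\mathcal M,e_B\rangle q$ carries an $N$-central positive functional equal to $\tau$ on $q\mathcal Mq$. For $B=\mathbb C$, this is amenability.

Let $\mathcal G$ be the normalizer of $A$ in $\mathcal M$, so that $P=\mathcal G''$. Since $A'\cap\mathcal M\subset P$, we have $P'\cap\mathcal M=Z(P)$. Let $z$ be the sum of a maximal orthogonal family of projections $q\in Z(P)$ with $Pq$ amenable relative to $B$. Then $Pz$ is amenable relative to $B$. Put $p=1-z$, which we may assume is nonzero. Maximality gives:

**(∗)** *Every $P$-central positive functional $\Psi$ on $\langle\mathcal M,e_B\rangle$ with $\Psi|_{\mathcal M}\le\tau$ and $\Psi(z)=0$ is zero.*

Indeed, the density $d$ of $\Psi|_{\mathcal M}$ lies in $Z(P)p$. If $q=1_{[\epsilon,1]}(d)$ were nonzero, the functional $\Psi(qd^{-1/2}\,\cdot\,d^{-1/2}q)$ would contradict maximality.

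We must show that $Pp$ is rigid. We apply Section 4.1 with $Q=Ap$ and $\mathcal L=\bigoplus_{t>0}\mathcal H_tp$, noting that $Ap\not\prec B$. Put
$$\zeta_t=p\,e(\xi_tp).$$
The main task is to prove that $\|\zeta_t\|\to0$.

**Step 1: almost invariant vectors.** For $u\in\mathcal G$, right multiplication by $u^*$ on $\mathcal L$ implements an automorphism of $\mathcal C$ that acts only on the factor $Q^{\mathrm{op}}$. This automorphism preserves split functionals. So right multiplication by $u^*$ commutes with $e$, and it induces an automorphism $\theta_u$ of $\mathcal R$ fixing $B$. It follows that
$$\|u\zeta_tu^*-\zeta_t\|\le|u|_t\qquad(u\in\mathcal G).\tag{5.1}$$

Let $\eta_t$ be the vector in the positive cone of $L^2M\otimes L^2\mathcal R$ that represents the functional of $\zeta_t$ on $M\bar\otimes\mathcal R$. This standard form is an $\mathcal M$-bimodule. Let $U_u$ be the canonical implementation of $\theta_u$ on $L^2\mathcal R$. It commutes with both actions of $B$.

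The unitary $\eta\mapsto u(U_u\eta)u^*$ is the canonical implementation of $\operatorname{Ad}u\circ(\mathrm{id}\otimes\theta_u)$. So (5.1) and the Powers–Størmer inequality in standard form [Haa] give
$$\|u(U_u\eta_t)u^*-\eta_t\|^2\le2|u|_t\qquad(u\in\mathcal G).\tag{5.2}$$
For $a\in\mathcal U(A)$, the unitary $\rho(a^*p)$ itself belongs to $\mathcal R$. So (5.1) also gives
$$\|a\rho(a^*p)\eta_t-\eta_t\|\le|a|_t.\tag{5.3}$$
Finally, $p\eta_t=\eta_t$, and there are $k_t\in\mathcal M$ with $0\le k_t\le p$ such that
$$\langle x\eta_t,\eta_t\rangle=\langle x\zeta_t,\zeta_t\rangle=\tau(xk_t)\qquad(x\in\mathcal M).$$

**Step 2: the vectors are uniformly rigid.** For $r>0$, let $\alpha:M\to\widetilde M$ be the dilation of $\varphi_r$ from Lemma 2.1, with its map $m$ and bimodule $\mathcal K$. We let $\alpha$ and $m$ act on the first leg of $L^2M\otimes L^2\mathcal R$. For $x\in B\bar\otimes\widetilde M$,
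$$\|x\,\alpha(\eta_t)\|^2=\tau(\alpha^*(x^*x)k_t)\le\|x\|_2^2 .$$
The same bound holds for right multiplication, because $\eta_t$ is fixed by the modular conjugation.

The vector $\vartheta=m(\eta_t)\in\mathcal K\otimes L^2\mathcal R$ is the projection of $\alpha(\eta_t)$ onto $(L^2\widetilde M\ominus L^2M)\otimes L^2\mathcal R$. This projection is $\mathcal M$-bimodular and commutes with every $U_u$. Hence, for $x\in\mathcal M$ and $u\in\mathcal G$,
$$\|x\vartheta\|\le\|x\|_2,\qquad\|z\vartheta\|\le|p|_r,\qquad\|u(U_u\vartheta)u^*-\vartheta\|\le2|u|_r+(2|u|_t)^{1/2}.\tag{5.4}$$

By (K2), we may regard $\vartheta$ as a vector in $(L^2M\otimes L^2M)^{\oplus\mathbb N}\otimes L^2\mathcal R$. On this space, the left action of $\mathcal M$ extends to $B\bar\otimes\mathbb B(L^2M)$. The extension commutes with the right action of $\mathcal M$ and with every $U_u$.

Take any sequences $r_n,t_n\to0$. Let $\Psi$ be a weak$^*$ limit point of the corresponding vector functionals on $\langle\mathcal M,e_B\rangle$. By (5.4), $\Psi|_{\mathcal M}\le\tau$, $\Psi(z)=0$, and $\Psi$ is $\mathcal G$-central. The span of $\mathcal G$ is $\|\cdot\|_2$-dense in $P$, so the Cauchy–Schwarz inequality shows that $\Psi$ is $P$-central. By (∗), $\Psi=0$.

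Thus $\|m(\eta_t)\|\to0$ as $(r,t)\to(0,0)$. Since $1-\varphi_r\le1-\varphi_{2r}$ on $L^2$, we have $\|\alpha(\eta_t)-\eta_t\|^2\le2\|m(\eta_t)\|^2$. Therefore
$$\omega(r):=\limsup_{t\to0}\|\alpha(\eta_t)-\eta_t\|\longrightarrow0\qquad(r\to0).\tag{5.5}$$

**Step 3: the vectors tend to zero.** Let $k$ be any weak$^*$ limit point of $k_t$ as $t\to0$. By (5.1), $k$ commutes with $A$.

Fix $r>0$ and $a\in\mathcal U(A)$. The unitary $\rho(a^*p)$ commutes with $B\bar\otimes\widetilde M$. Compare (5.3) with its image under $\alpha$ to get
$$\|(\alpha(a)-a)\eta_t\|\le2|a|_t+2\|\alpha(\eta_t)-\eta_t\|.$$
The square of the left side is $\tau(|\alpha(a)-a|^2k_t)$. Letting $t\to0$ gives $\|(\alpha(a)-a)k^{1/2}\|_2\le2\omega(r)$. Hence
$$|ak|_r\le|k|_r+2\omega(r)\qquad\text{for all }a\in\mathcal U(A).$$
It follows that
$$\|a(k\zeta_r)a^*-k\zeta_r\|\le|ak|_r+|k|_r\le2|k|_r+2\omega(r).$$

By convexity and Lemma 4.1, $\|k\zeta_r\|\le2|k|_r+2\omega(r)$. By (5.5), $\tau(k^2k_r)=\|k\zeta_r\|^2\to0$ as $r\to0$. Thus $\tau(k^3)=0$, and $k=0$. Since the limit point $k$ was arbitrary, $\|\zeta_t\|^2=\tau(k_t)\to0$.

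**Step 4: conclusion.** We have $\kappa_t(Ap)\le\|\zeta_t\|+|p|_t\to0$. By Theorem 4.2, $Ap$ is rigid.

For each $u\in\mathcal G$, the algebra $(A\cup\{u\})''$ is amenable, since it is generated by an amenable algebra and a cyclic group normalizing it. Corollary 4.3, applied to $(A\cup\{u\})''p$, gives
$$|up|_{2t}\le20\,\varepsilon_t(Ap)\qquad\text{for all }u\in\mathcal G.$$
By convexity, $p\xi_{2t}p$ lies within $20\,\varepsilon_t(Ap)$ of a $\mathcal G$-central vector, and this vector is $P$-central. Consequently
$$\varepsilon_{2t}(Pp)\le40\,\varepsilon_t(Ap)+2|p|_{2t}\to0.$$
So $Pp$ is rigid. ∎

## 6. Proofs of the corollaries

First note that a subalgebra $Q$ of an approximately rigid algebra $P$ is approximately rigid. Suppose $Pz$ is amenable and $P(1-z)$ is rigid, and let $z'\in Z(Q)$ be the support of $E_Q(z)$. Then $Qz'\cong Qz$ is amenable, and $Q(1-z')\subset P(1-z)$ is rigid.

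**Corollary D.** In case 1, Theorem B places both $Q_1$ and $Q_2$ in the envelope of the given subalgebra. In case 2, both lie in the algebra generated by its normalizer, which is approximately rigid by Theorem C. ∎

**Corollary E, part 1.** A factor $N$ is $L^2$-rigid in the sense of [Pe] if it is rigid for every coarse derivation on every tracial $M\supset N$. Let $A\subset N$ be diffuse, regular and amenable. Then $N\subset\mathcal N_M(A)''$, so $N$ is approximately rigid by Theorem C. Being a nonamenable factor, $N$ is rigid.

By [DI, Theorem 1.1], a factor with an unbounded coarse derivation whose domain contains a non-amenability set is not $L^2$-rigid. So it has no Cartan subalgebra. ∎

**Corollary E, part 2.** We prove a more general statement. Let $G$ act on a tracial algebra $D$, preserving the trace, and put $N=D\rtimes G$. Then *every regular amenable $A\subset N$ satisfies $A\prec_N D$.*

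Since $\beta_1^{(2)}(G)>0$, the group $G$ is nonamenable and has an unbounded cocycle $c:G\to\ell^2_{\mathbb R}(G)$ [PT]. Use the derivation (3.2) on $M=L(G)$, and take $B=N$. As in [PV], define the embedding
$$\Theta:N\to B\bar\otimes M,\qquad\Theta(du_g)=du_g\otimes u_g.$$

Suppose $A\not\prec_ND$. Then there are unitaries $a_n\in A$ all of whose Fourier coefficients tend to zero in $2$-norm. The unitaries $\Theta(a_n)$ show that $\Theta(A)\not\prec B$. Apply Theorem C to $\Theta(A)$. The resulting algebra $P$ contains $\Theta(N)$, and hence every $u_g\otimes u_g$.

If $z\ne0$, let $\Psi$ witness the relative amenability of $Pz$. Then $F\mapsto\Psi(z(1\otimes F)z)/\tau(z)$ is an invariant mean on $\ell^\infty(G)$, which is impossible. So $z=0$ and $P$ is rigid. But
$$|u_g\otimes u_g|_t^2=2\big(1-e^{-t\|c(g)\|^2}\big)$$
has supremum $2$ over $g\in G$, for every $t>0$. This contradiction proves that $A\prec_ND$.

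For $D=\mathbb C$, the statement excludes diffuse regular amenable subalgebras of $L(G)$, and in particular Cartan subalgebras. For $D=L^\infty(X)$ with a free ergodic action, we use Popa's theorem [Po06a, Theorem A.1]: Cartan subalgebras $A,D$ of a $\mathrm{II}_1$ factor with $A\prec D$ are unitarily conjugate. ∎

**Corollary E, part 3.** Under finite free Fisher information, the variables satisfy no algebraic relation and have no atoms [MSW], and the free difference quotient $\partial_2$ is closable [Vo]. So $\partial_2$ is a coarse derivation on $M=W^*(X_1,\dots,X_n)$ that vanishes on the diffuse algebra $W^*(X_1)$.

By Theorem A, the envelope of $W^*(X_1)$ lies in $\ker\partial_2$, so it does not contain $X_2$. By Theorem B, $M$ is not approximately rigid. By Theorem C, it has no diffuse regular amenable subalgebra. ∎
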